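\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand\ip[2]{\langle{#1},{#2}\rangle}
\newcommand\dd{\mathrm d}
\newcommand\BR{\mathbb R}
\newcommand\BC{\mathbb C}
\newcommand\BZ{\mathbb Z}
\newcommand\BD{\mathbb D}
\newcommand\BCP{\mathbb{CP}}
\newcommand\CG{\mathcal G}
\newcommand\CQ{\mathcal Q}
\newcommand\vep{\varepsilon}
\newcommand\gm{\gamma}
\newcommand\sm{\sigma}
\newcommand\Ld{\Lambda}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[A dimension-free homotopic criterion]{A Dimension-Free Homotopic Criterion for Maps of $2$-Dilation Less Than Two}
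\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a map from $S^n$ to $S^m$, $n>m\geq8$, is homotopically trivial if its $2$-dilation is less than $2$. The best earlier bound, obtained by mean curvature flow, tends to $1$ as $m\to\infty$ with $n-m$ fixed. For self-maps of $S^m$, $m\geq 8$ even, the same hypothesis forces the degree to be $0$ or $\pm1$, and there the constant is sharp. We also construct a homotopically non-trivial map $S^{m+1}\to S^m$ whose $2$-dilation is smaller than that of the Hopf fibrations. The proof of the criterion uses holomorphic sections over hemispheres and framed bordism.
\end{abstract}

\maketitle

\section{Introduction}

Our point of departure is the following theorem of Tsai, Tsui and Wang \cite{TTW}, with its consequence for unit spheres.

\begin{thm}[\cite{TTW}]\label{thm_TTW}
Let $\Sigma_1$ and $\Sigma_2$ be compact Riemannian manifolds of dimensions $n\geq m\geq2$, with sectional curvatures $\kappa_1\geq1$ and $\kappa_2<\frac{2n-m-1}{m-1}$. The mean curvature flow of the graph of an area-decreasing map $\Sigma_1\to\Sigma_2$ exists and is graphical for all time, and converges smoothly to the graph of a constant map.
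\end{thm}

\begin{cor}[\cite{TTW}]\label{cor_TTW}
For $n\geq m\geq2$, a smooth map $S^n\to S^m$ of $2$-dilation less than $\frac{2n-m-1}{m-1}$ is homotopically trivial.
\end{cor}

Here the \emph{$2$-dilation} of $f$ is $\sup\lambda_1\lambda_2$, where $\lambda_1\geq\lambda_2\geq\cdots$ are the singular values of $\dd f$, and \emph{area-decreasing} means that it is less than one. Let $\vep(n,m)$ be the infimum of the $2$-dilation over homotopically non-trivial maps $S^n\to S^m$. Gromov \cite{Gr} showed that $\vep(n,m)>0$, and Tsui and Wang \cite{TW} that $\vep(n,m)\geq1$. See \cite{ASS} for two-dimensional targets, \cite{LTW} for the equality case of Theorem \ref{thm_TTW}, and \cite{HT} for other contraction conditions. To our knowledge, the constant of Corollary \ref{cor_TTW} has not been improved for any $m\geq3$.

For a fixed stem $n-m>0$, that constant tends to $1$ as $m\to\infty$. The Lipschitz constant behaves differently \cite{Ol,La}. If $n>m$, the Borsuk--Ulam theorem gives a point with $f(x)=f(-x)$, and a map of Lipschitz constant less than $2$ then misses $-f(x)$. This argument does not apply to the $2$-dilation, which gives no control of lengths. Our main theorem says that the conclusion holds nevertheless.

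\begin{thm}\label{thm_main}
Let $n>m\geq8$. Every smooth map $S^n\to S^m$ of $2$-dilation less than $2$ is homotopically trivial.
\end{thm}

This improves Corollary \ref{cor_TTW} whenever $n<\frac{3m-1}2$, and asymptotically doubles it in every stem. It follows from a statement with no pointwise hypothesis. By a \emph{hemisphere} we mean a half of a great $2$-sphere. Areas are counted with multiplicity.

\begin{thm}\label{thm_hemi}
Let $n\geq m\geq8$, and let $f:S^n\to S^m$ be a smooth map with $\Area(f|_H)<4\pi$ for every hemisphere $H$.
\begin{enumerate}
\item If $n>m$, the class of $f$ in the stable stem $\pi^s_{n-m}$ is zero.
\item If $n=m$ is even, then $|\deg f|\leq1$.
\end{enumerate}
\end{thm}

For $n\leq2m-2$, Theorem \ref{thm_main} follows from (1) and the Freudenthal theorem. For larger $n$ it is contained in Corollary \ref{cor_TTW}. Part (2) is sharp, since there are maps of degree two with $2$-dilation arbitrarily close to $2$.

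The Hopf fibrations have $2$-dilation $4$, and \cite{TTW} asks whether $4$ is the right bound in their dimensions. The Lipschitz case suggests that it might be right for all $n>m$. It is not.

\begin{cor}\label{cor_eta}
For $m\geq8$, one has $2\leq\vep(m+1,m)<4$.
\end{cor}

We do not determine $\vep(m+1,m)$, and the question of \cite{TTW} for $S^7\to S^4$ and $S^{15}\to S^8$ remains open.

The proof replaces $f$ by a path of connections whose curvature is controlled by area. Sweeping the domain out by surfaces goes back to \cite{Gr}. The use of Grothendieck's splitting together with curvature bounds is familiar from \cite{MM}; see also \cite{Ch}. Lemma \ref{lem_basis} is a concrete form of that splitting for parabolic bundles \cite{MS}. The new ingredients are Proposition \ref{prop_ext} and the bordism argument that takes the place of the Borsuk--Ulam theorem.

Section \ref{sec_pre} sets up the connections, and section \ref{sec_hol} studies their holomorphic sections. Theorem \ref{thm_hemi} is proved in section \ref{sec_main}. Section \ref{sec_ex} contains the examples and an analogue for complex projective spaces. In section \ref{sec_com} we record a weaker curvature condition under which Theorem \ref{thm_TTW} holds.

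\section{Preliminaries}\label{sec_pre}

Until the end of section \ref{sec_main}, $f$ is as in Theorem \ref{thm_hemi}. Put $N=m+1$ and $p=\lfloor N/2\rfloor\geq4$. By compactness there is $\vep>0$ with
\begin{equation}\label{area}
\Area(f|_H)<2\pi(2-4\vep)\quad\text{for every hemisphere }H.
\end{equation}
If $\zeta\in\mathfrak{so}(N)$ has eigenvalues $\pm i\zeta_j$, and an additional $0$ when $N$ is odd, we call $\zeta_1\geq\dots\geq\zeta_p\geq0$ its \emph{weights} and put $\|\zeta\|=\sum\zeta_j$. Inner products are extended complex bilinearly.

\subsection{A path of connections}
Choose a smooth $\beta:[0,2]\to[0,1]$ with $\beta(0)=0$ and $\beta=1$ on $[1,2]$. On $E=S^n\times\BR^N$ consider the metric connections
\[\nabla^s=\dd+\beta(s)\,(f\,\dd f^T-\dd f\,f^T).\]
Constant sections are parallel for $s=0$, and $f$ is parallel for $s\geq1$. The curvature is $F^s=\beta(2-\beta)\,\dd f\wedge\dd f^T$, so
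\begin{equation}\label{curv}
\|F^s(u,v)\|\leq|\dd f(u)\wedge\dd f(v)|.
\end{equation}

We identify a great circle $\gm$ with the plane that it spans. The hemispheres bounded by $\gm$ are the $H_\phi$ with center $\phi\in S(\gm^\perp)\cong S^{n-2}$. Orient $\gm$ and let $t$ be arclength. Then $H_\phi$ has a conformal coordinate $z$ with $|z|\leq1$, $z(\phi)=0$ and $z=e^{it}$ on $\gm$. The connection $\nabla^s$ makes $E_\BC|_{H_\phi}$ holomorphic. Holomorphic sections are assumed smooth up to the boundary. Reversing the orientation of $\gm$ conjugates the complex sections used below and leaves their real parts unchanged.

\subsection{Frequencies}
Fix $b=(\gm,s)$. The operator $D=-i\nabla^s_t$ on $E_\BC|_\gm$ is self-adjoint. Its spectrum is $\{\pm a_j\}+\BZ$, together with $\BZ$ when $N$ is odd. Here $\frac12\geq a_1\geq\dots\geq a_p\geq0$, and the $2\pi a_j$ are the angles of the holonomy.

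The \emph{frequencies} of a section are the eigenvalues that occur in its expansion, and its \emph{order} is their supremum. For a section over a hemisphere, these words refer to the boundary values. Multiplication by $z$ adds one to the frequencies, and conjugation changes their sign. The inner product of eigensections of frequencies $\nu,\nu'$ is a multiple of $e^{i(\nu+\nu')t}$, and vanishes unless $\nu+\nu'\in\BZ$. In particular, a real section with frequencies in $(-\frac12,\frac12)$ has constant length.

\subsection{Logarithms}
A \emph{logarithm} at $b$ is a parallel skew endomorphism $\zeta$ of $E|_\gm$ such that $\nabla^s_t-\zeta$ has trivial holonomy. Let $V$ be the $N$-dimensional real space $\ker(\nabla_t^s-\zeta)$. The frequencies of $V_\BC$ are the eigenvalues of $-i\zeta$. An orthonormal basis of $V$ is a loop of frames of $\BR^N$. We call $\zeta$ \emph{even} if this loop is contractible and \emph{odd} otherwise. Thus $\zeta$ is odd exactly when the holonomy in $\mathrm{Spin}(N)$ is $-\exp(-2\pi\zeta)$. Changing the rotation speed of $\zeta$ in one invariant plane by $1$ changes the parity.

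Given a hemisphere $H$ bounded by $\gm$, glue $E_\BC|_H$ to the trivial bundle with fiber $V_\BC$ over $\{|z|\geq1\}$. This gives a holomorphic orthogonal bundle $\hat E$ over $\BCP^1$; see \cite[Chapter 8]{PS}. Its sections are the holomorphic sections over $H$ with boundary values $\sum_{j\geq0}z^{-j}v_j$, $v_j\in V_\BC$. By Grothendieck's theorem \cite{Gro}, its structure group reduces to a maximal torus. So $\hat E$ is the sum of the $\mathcal O(d_j)\oplus\mathcal O(-d_j)$, $d_j\geq0$, and of $\mathcal O$ when $N$ is odd. Moreover,
\begin{equation}\label{parity}
h^0(\hat E(-1))=\sum d_j\quad\text{has the parity of }\zeta.
\end{equation}

\section{Holomorphic Sections over Hemispheres}\label{sec_hol}

\begin{lem}\label{lem_basis}
Fix $b$ and $H$. The holomorphic sections over $H$ of finite order have a $\BC[z]$-basis $\psi_1,\dots,\psi_N$ whose components of top frequency are pointwise independent. Their orders are $\pm\mu_1,\dots,\pm\mu_p$, and $0$ when $N$ is odd, where
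\begin{equation}\label{mu}
\mu_1\geq\dots\geq\mu_p\geq0,\qquad\sum\mu_j<2-4\vep.
\end{equation}
There is an even logarithm with weights $\mu_j$.
\end{lem}

\begin{proof}
These are the sections of $\hat E$ with a possible pole at $\infty$, for any logarithm. They form a free module of rank $N$, and the orders of its non-zero elements form a discrete set bounded below. Choose a basis whose orders $\nu_j$ have minimal sum. If the top components were dependent, there would be a relation among some with orders congruent modulo $\BZ$, since their values are eigenvectors of the holonomy. Adding multiples of the form $cz^k\psi_j$ would then lower the largest of these orders. So they are independent. It follows that the $\nu_j$ represent the spectrum of $D$ modulo $\BZ$, with multiplicity, and that $\sum P_j(z)\psi_j$ has order $\max(\deg P_j+\nu_j)$.

The determinant of the basis is a polynomial of degree $\sum\nu_j$ without zeros, so $\sum\nu_j=0$. Hence $\ip{\psi_j}{\psi_{j'}}\neq0$ for some permutation $j\mapsto j'$. This is a polynomial of degree at most $\nu_j+\nu_{j'}$. These sums are therefore non-negative, and since they add up to zero, they all vanish. This proves the symmetry of the orders.

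Let $\Psi$ be the wedge product of the $\psi_j$ with $\nu_j<0$. Extend the bundle to the flat cylinder $z=e^{r+it}$, $r\geq0$, by pulling back from $\gm$, and extend $\psi_j$ holomorphically as $e^{rD}\psi_j$. The determinant stays constant, so $\Psi$ has no zero. The function $\log|\Psi|$ is $C^1$ across $\gm$ by the Cauchy--Riemann equation, and is subharmonic on the cylinder. On $H$ it satisfies $\Delta\log|\Psi|\geq-\|F^s\|$, because $\|\cdot\|$ bounds the operator norm on every exterior power. Since $\partial_r\log|\Psi|\to-\sum\mu_j$, integration gives $2\pi\sum\mu_j\leq\int_H\|F^s\|$. Now \eqref{area} and \eqref{curv} give \eqref{mu}.

Decomposing the holonomy into invariant planes gives a logarithm with weights $\mu_j$. If some $\mu_j\in\frac12+\BZ$, reversing the rotation in that plane changes the parity, so the logarithm can be taken even. Otherwise let $d_j$ be the integer nearest to $\mu_j$, and form $\hat E$ with the logarithm of weights $a_j<\frac12$. The sections of $\hat E(k)$ are those of order less than $k+\frac12$, so $\hat E$ has degrees $\pm d_j$. By \eqref{parity} this logarithm has parity $\sum d_j$. The one with weights $\mu_j$ differs from it by $\sum d_j$ unit changes, and is even.
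\end{proof}

\subsection{Two open sets}
Let $X$ be a compact connected submanifold of the Grassmannian $G_2(\BR^{n+1})$ of unoriented great circles, and put $B=X\times[0,2]$. Define the continuous function
\[\tau=a_4+\vep\quad\text{on }B.\]
Since $a_j\leq\mu_j$, \eqref{mu} gives $\tau<\frac12$.

Let $\CG\subset B$ be the set where $\mu_1<1-\tau$ for every hemisphere bounded by $\gm$. Equivalently, no non-zero holomorphic section has order at most $\tau-1$. This is an injectivity condition for a compact family of Fredholm problems, so $\CG$ is open. It contains $\{s=0\}$.

Let $U\subset B$ be the set where there is an odd logarithm with
\begin{equation}\label{U}
\zeta_1+\zeta_2<1-\vep,\qquad\zeta_1+\zeta_2+\zeta_3-\zeta_4<1.
\end{equation}
Because $\mathrm{Spin}(N)$ is simply connected, $\zeta\mapsto\exp(2\pi\zeta)$ maps $\{\zeta_1+\zeta_2<1\}$ diffeomorphically onto an open subset of it. So $U$ is open, and this logarithm is unique and depends smoothly on $b$. Over $U$, the symbols $V$ and $\hat E$ refer to it. Note that
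\begin{equation}\label{gap}
\zeta_4=a_4<\tau<1-\zeta_1\quad\text{on }U.
\end{equation}

\begin{lem}\label{lem_cover}
We have $B=\CG\cup U$. For $b\in U$ and every hemisphere,
\[\hat E\cong\mathcal O(1)\oplus\mathcal O^{N-2}\oplus\mathcal O(-1).\]
\end{lem}

\begin{proof}
Suppose $\mu_1\geq1-\tau$ for some hemisphere. By Lemma \ref{lem_basis} there is an odd logarithm with weights $|\mu_1-1|,\mu_2,\dots,\mu_p$, in some order. If $\mu_1\geq1$, their sum is less than $1-4\vep$, and \eqref{U} holds.

Otherwise put $u=1-\mu_1\leq\tau$ and $u'=\min(u,\mu_4)$. Then $u-u'\leq\vep$. For the list $\mu_2,\dots,\mu_p,u'$, put in decreasing order, both left sides of \eqref{U} are at most
\[\mu_2+\mu_3+\mu_4-u'<1-4\vep+u-u'\leq1-3\vep.\]
Replacing $u'$ by $u$ increases them by at most $\vep$. Hence $b\in U$.

Now let $b\in U$, and relabel the $\mu_j$ so that $\mu_j\equiv\pm\zeta_j$ modulo $\BZ$. Sections of $\hat E(-1)$ have order at most $\zeta_1-1<0$. So $h^0(\hat E(-1))\leq\sum n_j$, where $n_j$ counts the integers $k\geq0$ with $\mu_j-k\geq1-\zeta_1$. Using $\zeta_j<1-\zeta_1$ for $j\geq2$, one finds that $\mu_j\geq n_j-\zeta_j$ if $n_j>0$, and $\mu_j=\zeta_j$ if $n_j=0$. If $\sum n_j\geq3$, then
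\[\sum\mu_j\geq\sum\zeta_j+\sum_{n_j>0}(n_j-2\zeta_j)\geq3-\zeta_1-\zeta_2-\zeta_3+\zeta_4>2,\]
contrary to \eqref{mu}. Thus $h^0(\hat E(-1))\leq2$, and it equals $1$ by \eqref{parity}.
\end{proof}

\subsection{A locally constant homotopy class}
Let $\sm$ be a real unit section of $E|_\gm$ with frequencies in $(-\tau,\tau)$. Let $\CQ(\sm)$ be the set of smooth complex sections $\chi$ over $\gm$ such that $\ip\chi\chi=1$ and $\chi-\sm$ has order at most $-\tau$. Their real parts have length at least one.

A compact family of such real parts has a standard contraction to $\sm$ through nowhere zero sections. Apply $e^{rD}$, which preserves $\ip\chi\chi=1$, until $|e^{rD}(\chi-\sm)|<1$. Then move linearly to $e^{rD}\sm$, and let $r$ return to $0$. Take real parts throughout.

A \emph{datum} at $b$ consists of such a $\sm$ and of holomorphic sections $\psi_\phi$ over $H_\phi$, continuous in $\phi$, with $\psi_\phi-\sm$ of order at most $-\tau$. The holomorphic function $\ip{\psi_\phi}{\psi_\phi}-1$ has only negative frequencies, so it vanishes. In particular, $\psi_\phi|_\gm\in\CQ(\sm)$.

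Identify $S^n$ radially with the boundary of the product of unit discs $\BD(\gm)\times\BD(\gm^\perp)$. A datum defines a map $S^n\to\BR^N\setminus0$. On $\BD(\gm)\times\{\phi\}\cong H_\phi$ take $\re\psi_\phi$. On $\partial\BD(\gm)\times\BD(\gm^\perp)$ use the standard contraction. Denote the homotopy class of this map by $c(b)\in\pi_n(S^m)$. Any extension of $\phi\mapsto\psi_\phi|_\gm$ to a map $\BD(\gm^\perp)\to\CQ(\sm)$ gives the same class, as one sees by applying the standard contraction to the extension.

For $s>1$ there is the datum $\sm=\psi_\phi=f$, of class $[f]$, whether or not $b\in\CG$. Put $\CG'=\CG\cup\{s>1\}$, and use this datum to define $c$ on $\CG'\setminus\CG$.

\begin{lem}\label{lem_c}
The function $c$ is well defined and locally constant on $\CG'$. It equals $0$ for $s=0$ and $[f]$ for $s>1$. Over a finite $2$-complex $K_0$ smoothly embedded in $\CG'$, data of class $c$ can be chosen continuously.
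\end{lem}

\begin{proof}
Let $b\in\CG$. Choose $\tau'$ outside the spectrum with $\tau<\tau'<1-\max_\phi\mu_1$. If $\nu>-\tau'$ and $\nu\equiv\nu_j$ modulo $\BZ$, then $\nu-\nu_j\geq0$. So the eigenspace of frequency $\nu$ is spanned by the top components of the holomorphic sections $z^{\nu-\nu_j}\psi_j$. By elimination from the top, the holomorphic sections of order less than $\tau'$ project onto the sum of the eigenspaces with $|\nu|<\tau'$. Near $b$ this is a surjection of vector bundles. Hence every $\sm$ belongs to a datum, and this can be done continuously near $b$.

The possible $\sm$ form the unit sphere of a space of dimension at least $N-6\geq3$, and for each $\sm$ the families $\psi_\phi$ form an affine space. So $c$ is well defined and locally constant. Constant sections give $c=0$ at $s=0$.

Without the normalization $|\sm|=1$, data can be added and multiplied by cut-off functions. Start with the datum $f$ times a cut-off supported in $\{s>1\}$ and equal to one near $K_0\setminus\CG$. Add a small generic combination of finitely many local data supported in $\CG$, whose $\sm$'s span at least three dimensions wherever the cut-off is not one. Since $\dim K_0\leq2$, the resulting $\sm$ has no zero, and we normalize.
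\end{proof}

\subsection{Two plane bundles}
Let $b\in U$, and let $\ell\subset\hat E$ be the subbundle $\mathcal O(1)$. For reasons of degree, $\ell$ is isotropic and $\ell^\perp=\mathcal O(1)\oplus\mathcal O^{N-2}$. So the sections of $\hat E$ span $\ell^\perp$, and $\ell^\perp/\ell$ is trivial. The real parts of the fibers at $0$ and $\infty$ are planes
\[\Pi=\re\ell_0\subset\BR^N,\qquad\Ld=\re\ell_\infty\subset V,\]
which depend smoothly on $(b,\phi)$. An orientation of $\gm$ makes $\gm$, $\Pi$ and $\Ld$ complex lines. If $\psi$ is a section of $\ell$ vanishing at $\infty$, then $\psi(0)\otimes z\mapsto(z\psi)(\infty)$ identifies $\ell_0\otimes\gm^*$ with $\ell_\infty$. Hence
\begin{equation}\label{euler}
e_\Ld=e_\Pi-e_\gm.
\end{equation}
These Euler classes have coefficients in $\BZ^x$, the integers twisted by $x=w_1(\gm)$. Plane bundles with $w_1=x$ are classified by $H^2(\,\cdot\,;\BZ^x)$, and $S(\gm^\perp)$ is $2$-connected. So, as abstract bundles, $\Pi$ and $\Ld$ are pulled back from $U$. We use the same letters for the bundles over $U$.

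\begin{prop}\label{prop_ext}
Let $K$ be a finite complex of dimension at most $3$, smoothly embedded in $U$, and let $K_0\subset\CG'$ be a subcomplex of dimension at most $2$. There is a map $\Phi:K\times S^n\to\BR^N$ such that
\begin{enumerate}
\item for $b\in K_0$, the map $\Phi(b,\cdot)$ has no zero and has class $c(b)$;
\item the pull-back of $\Ld$ to $\Phi^{-1}(0)$ has a nowhere zero section $\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
For $b\in U$, consider pairs $(v,\psi)$ made of a map $v:\BD(\gm^\perp)\to V\setminus0$ and of sections $\psi_\phi\in H^0(\hat E)$, continuous in $\phi\in S(\gm^\perp)$, with
\begin{equation}\label{pair}
\re\psi_\phi(\infty)=v(\phi),\qquad\re\ip{\psi_\phi}{\psi_\phi}\geq0.
\end{equation}
Note that $\ip{\psi_\phi}{\psi_\phi}$ is constant on $\BCP^1$. Such a pair defines a map $S^n\to\BR^N$. On $H_\phi$ take $\re\psi_\phi$. On $\{e^{it}\}\times\BD(\gm^\perp)$, take the values at $t$ of the following elements of $V$: on an outer collar, $\re\psi_\phi(e^{it}/r)$ with $r$ going from $1$ to $0$; on the remaining disc, $v$.

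Choose data over $K_0$ by Lemma \ref{lem_c}. By \eqref{gap}, we have $\sm\in V$ and
\[\psi_\phi|_\gm=\sm+\delta_\phi+\sum_{j\geq1}z^{-j}v_j,\]
where $\delta_\phi,v_j\in V_\BC$ and $\delta_\phi$ has order at most $-\tau$. So $\psi_\phi\in H^0(\hat E)$. The functions $\ip\sm{\delta_\phi}$ and $\ip{\delta_\phi}{\delta_\phi}$ are constant and have only negative frequencies, so they vanish. Put $v(r\phi)=\sm+r\re\delta_\phi$. Then $(v,\psi)$ is a pair. The sections $\sm+\delta_\phi+\sum r^jz^{-j}v_j$ and $\sm+r\delta_\phi$ all lie in $\CQ(\sm)$, so the map of this pair has no zero and has class $c(b)$.

We extend these pairs over $K$. The map $v$ extends because $V\setminus0$ is $2$-connected. Let $W=\Ld^\perp\subset V$, so that $\ell_\infty^\perp=W_\BC\oplus\ell_\infty$. If $w$ is the $W_\BC$-component of $\psi_\phi(\infty)$, then
\[\re\ip{\psi_\phi}{\psi_\phi}=|\re w|^2-|\im w|^2,\]
and $\re w$ is determined by $v(\phi)$. Thus \eqref{pair} is a convex condition on $\psi_\phi$. It has a continuous solution over $K$ with $\im w=0$. The given solution extends to a neighborhood of $K_0$, since the inequality is strict there. Joining the two with a cut-off defines $\Phi$.

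At a zero of $\Phi$, we have $\re\psi_\phi(z)=0$ for some $\phi$ and $z\in\BCP^1$. Then $\ip{\psi_\phi}{\psi_\phi}=-|\psi_\phi(z)|^2$, so $\psi_\phi(z)=0$ by \eqref{pair}. The image of $\psi_\phi$ in the trivial bundle $\ell^\perp/\ell$ therefore vanishes identically. Hence $v(\phi)\in\Ld$, and we take $\xi=v(\phi)$.
\end{proof}

Both properties survive small perturbations of $\Phi$, so we may assume transversality below.

\section{Proof of the Main Theorem}\label{sec_main}

Suppose first that $n>m$. We regard $c$ as taking values in $\pi^s_{n-m}$, and write $\alpha$ for the stable class of $f$. Choose a compact smooth domain $B_0\subset U\cap\{0<s<2\}$ whose interior contains the compact set $B\setminus\CG'$, and discard the components that miss this set. Since $\partial B_0\subset\CG'$, there is a homomorphism
\[J:H_1(B_0,\partial B_0;\BZ)\to\pi^s_{n-m},\qquad J(C)=c(\partial C).\]
We also apply $J$ to Poincar\'e dual classes. For generic $\gm_0\in X$, put $C_0=(\{\gm_0\}\times[0,2])\cap B_0$. By Lemma \ref{lem_c},
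\begin{equation}\label{jump}
J(C_0)=\alpha.
\end{equation}
Submanifolds of $B_0$ are understood to be compact and properly embedded.

\begin{lem}\label{lem_bord}
Let $M\subset B_0$ be a $3$-dimensional submanifold such that $TM$ is stably isomorphic to $\Ld|_M$. Let $C$ be the zero set of a generic section $\xi_0$ of $\Ld|_M$, oriented by any orientation of $TM-\Ld$. Then $J(C)=0$.
\end{lem}

\begin{proof}
Choose the stable isomorphism to be compatible with the orientation. Apply Proposition \ref{prop_ext} to $(M,\partial M)$, and extend $\xi$ to a section over $M\times S^n$. The zero set of the section $(\Phi,\xi_0)$ of $\BR^N\oplus\Ld$ is a closed stably framed manifold of dimension $n-m$. It is framed null-bordant, because $(\Phi,\xi)$ has no zero and the linear homotopy between the two sections has none over $\partial M$.

This manifold is the zero set of $\Phi$ on $C\times S^n$. By the Pontryagin construction, an arc of $C$ contributes the difference of the values of $c$ at its ends, up to a universal sign. A circle contributes zero, whatever its framing, since $\Phi$ can be deformed over it to a non-zero constant.
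\end{proof}

\subsection{The case $n\geq m+2$}
Take $X=G_2(\BR^{m+2})$. It has dimension $2m$, and $TX=(m+2)\gm-\gm\otimes_\BR\gm$. Its orientation character is $mx$, so a product of $m$ twisted Euler classes is dual to an element of $H_1(B_0,\partial B_0;\BZ)$. Exactly one plane is orthogonal to $m$ independent vectors, so $e_\gm^m$ is dual to a point of $X$. By \eqref{jump},
\[J(e_\gm^m)=\pm\alpha.\]
Since $n\geq m+2$, there is a point $\phi_0\in S^n$ orthogonal to $\BR^{m+2}$. Evaluating $\Pi$ at $\phi_0$ gives a map $P:B_0\to G_2(\BR^{m+1})$ that classifies $\Pi$. The target has dimension $2m-2$, so $e_\Pi^m=0$.

Let $\Ld'$ be the plane bundle with Euler class $e_\Pi+e_\gm$. For $0\leq2j\leq m-2$, let $M_j$ be the zero set of a generic section of
\[\Ld'\oplus\Pi^{\oplus2j}\oplus\gm^{\oplus(m-2-2j)}.\]
It has dimension $3$, and stably
\[TM_j-\Ld=(2j+4)\gm-\gm\otimes_\BR\gm-(\Ld+\Ld')-2j\,\Pi.\]
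By \eqref{euler}, $w(\Ld')=w(\Ld)$. In degrees at most two, each of $2\gm$, $\gm\otimes_\BR\gm$, $\Ld+\Ld'$ and $2\Pi$ has total Stiefel--Whitney class $1+x^2$. Since $(j+2)-1-1-j=0$, the classes $w_1$ and $w_2$ of $TM_j-\Ld$ vanish. On a $3$-complex this means that it is stably trivial. Lemma \ref{lem_bord} gives
\[J\big((e_\Pi^2-e_\gm^2)\,e_\Pi^{2j}\,e_\gm^{m-2-2j}\big)=0.\]
If $m$ is even, summing over $j$ yields $\pm\alpha=J(e_\Pi^m)=0$.

If $m$ is odd, it yields $\pm\alpha=J(e_\Pi^{m-1}e_\gm)=-J(e_\Pi^{m-1}e_\Ld)$. The class $e_\Pi^{m-1}$ is dual to a regular fiber $M$ of $P$. On $M$ the bundle $\Pi$ is trivial, so $x=0$ and $\Ld\cong\gm$ as real bundles. Then $TM-\Ld=(m+1)\gm-\gm\otimes_\BR\gm$ is stably trivial, because $m+1$ is even. Lemma \ref{lem_bord} gives $\alpha=0$.

\subsection{The case $n=m+1$}
Now there is no such $\phi_0$, but $\pi_1^s=\BZ_2$, and we work modulo $2$ unless stated otherwise. Take for $X\cong\mathbb{RP}^m$ the great circles through a fixed point. Then $e_\gm=0$, so $\Ld\cong\Pi$. Also $J(x^m)=\alpha$ by \eqref{jump}.

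\subsubsection*{A relation between $x$ and $e_\Ld$}
We claim that, for each $b\in B_0$, the map $S(\gm^\perp)\to G_2(\BR^{m+1})$ given by $\Pi$ is null-homotopic. On each component of $B_0$, a minimum point of $s$ lies on the boundary and has $s\leq1$. So it suffices to consider $b\in\CG\cap U$.

Identify $V$ with $\BR^N$ by evaluation at $z=1$. Moving along the positive real axis deforms $\ell_0$ to $\ell_\infty$. Choose a generator $y(\phi)$ of $\ell_\infty$ continuously. Write $y=y_++y_0+y_-$, with frequencies in $(\tau,\infty)$, $[-\tau,\tau]$ and $(-\infty,-\tau)$ respectively. A section of $\ell$ has boundary values $z^{-1}y+z^{-2}v_2+\cdots$. Its order exceeds $\tau-1$ because $b\in\CG$, so $y_+\neq0$. The non-zero isotropic vectors $y_++ry_0+r^2y_-$ deform $y$ to $y_+$. By \eqref{gap}, $y_+$ lies in a fixed isotropic subspace of complex dimension at most $3$. The space of non-zero isotropic vectors retracts to the Stiefel manifold $V_2(\BR^{m+1})$, which is $(m-2)$-connected. Since $m-2\geq5$, the claim follows.

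The bundle with fibers $S(\gm^\perp)\cong S^{m-1}$ has a section over the $(m-1)$-skeleton of $B_0$. By the claim, the resulting map to $G_2(\BR^{m+1})$ extends over the $m$-skeleton. The complementary bundle has rank $m-1$, so the degree $m$ part of $(1+x+e_\Ld)^{-1}$ vanishes on $B_0$. That is,
\begin{equation}\label{rel}
x^m=e_\Ld\,q
\end{equation}
for a polynomial $q$ in $x$ and $e_\Ld$. Let $M\subset B_0$ be a $3$-manifold dual to $q$: take a disjoint union of generic zero sets, one for each monomial. Triangulate $B_0$ with $M$ as a subcomplex. Apply Proposition \ref{prop_ext} to the union $K$ of $M$ and the $2$-skeleton, with $K_0=K\cap\partial B_0$.

\subsubsection*{A winding number}
Let $Y\to K$ be the circle bundle of $\Ld$. In $Y\times S^n$ consider the set where $\Phi=0$ and the point of $Y$ is $\xi/|\xi|$. It is cut out by $\Phi$ and one angle. Pull back the corresponding Thom class, of degree $N+1=n+1$, and integrate over $S^n$. This gives an element of $H^1(Y,Y|_{K_0};\BZ^x)$. Its integral over a fiber is the algebraic number of zeros of a map $S^n\to\BR^n$, which is zero. By the Gysin sequence, it comes from a class
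\[\theta\in H^1(K,K_0;\BZ^x)=H^1(B_0,\partial B_0;\BZ^x).\]
Given a curve $C'\subset M$ and a generic non-zero section of $\Ld$ along it, $\theta(C')$ counts the zeros of $\Phi$ over $C'$ at which $\xi$ is a positive multiple of that section.

Extended by zero, $\theta$ lies in $H^1(B,\partial B;\BZ^x)\cong H^0(\mathbb{RP}^m;\BZ^x)=0$. Since $\theta$ is also a twisted integral class, its reduction modulo $2$ satisfies
\begin{equation}\label{theta}
\theta(C_0)=0,\qquad\mathrm{Sq}^1\theta=x\theta.
\end{equation}

\subsubsection*{The bordism}
Recall from \cite{KT} that the obstruction to a $\mathrm{Pin}^-$ structure is $w_2+w_1^2$, and that $\pi_1^s\to\Omega_1^{\mathrm{Pin}^-}$ is an isomorphism. Let $\xi_0$ be a generic section of $\Ld|_M$, with zero set $C$. By \eqref{rel}, $C$ is homologous to $C_0$. Since $w_2(M)=w_1(M)^2$, the obstruction for $TM-\Ld$ is $e_\Ld+x\,w_1(M)$. Choose a dual curve $C'$ disjoint from $C$, and a $\mathrm{Pin}^-$ structure on $TM-\Ld$ over $M\setminus C'$ that extends across no component of $C'$.

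The set
\[Z=\{\Phi=0,\ \xi_0\in\BR_{\geq0}\,\xi\}\subset M\times S^n\]
is a compact surface with stable tangent bundle $TM-\Ld$. Its boundary is the zero set of $\Phi$ over $C$. As in Lemma \ref{lem_bord}, the class of this boundary in $\Omega_1^{\mathrm{Pin}^-}$ is $J(C)=\alpha$. Removing a small disc around each point of $Z$ over $C'$ creates a non-bounding circle and leaves a $\mathrm{Pin}^-$ surface. Therefore
\[\alpha=\theta(C')=\theta(C)+\langle w_1(M)\,x\theta,[M]\rangle=\theta(C_0)+\langle\mathrm{Sq}^1(x\theta),[M]\rangle\]
by Wu's formula. Both terms vanish by \eqref{theta}. This proves part (1) of Theorem \ref{thm_hemi}.

\subsection{The case $n=m$ even}
Suppose that $d=\deg f\neq0$, and fix $s=2$. The splitting $E=\BR f\oplus f^*TS^m$ is parallel. If some $(\gm,2)$ were in $\CG$, we could choose a datum in the second summand. It would give a nowhere zero section of a bundle with Euler number $2d$. So every $(\gm,2)$ lies in $U$. By uniqueness, the logarithm commutes with the reflection in $f$. Hence $V=\BR f\oplus V'$, with $\Ld\subset V'$ and $\Pi\subset f^*TS^m$. The orthogonal complements of $\Ld$ in $V'$ and of $\Pi$ in $f^*TS^m$ are isomorphic, since $\ell^\perp/\ell$ is trivial along $\BCP^1$. Let $\chi'$ be their Euler class.

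The oriented Grassmannian of planes in $\BR^{m+1}$ has rational cohomology $\mathbb Q[e]/(e^m)$, where $e=e_\gm$. The cohomology of the manifold of pairs $(\gm,\phi)$ is free over it, with basis $1$ and the Euler class $\chi$ of $(\gm\oplus\BR\phi)^\perp$. Here $\chi^2=\pm e^{m-2}$, and $e\chi$ is the Euler class of $T_\phi S^m$.

Write $e_\Pi=ke$ and $\chi'=a\chi+a'e^{m/2-1}$. From $e_\Pi\chi'=\pm d\,e\chi$ we get $ka=\pm d$ and $a'=0$. The Euler class $e_\Ld\chi'=(k-1)a\,e\chi$ of $V'$ comes from the Grassmannian, so $k=1$. Finally, $\chi'^2$ is the top Pontryagin class of a stable inverse of $\Pi$, so $\chi'^2=\pm e_\Pi^{m-2}$. Thus $a^2=1$ and $d=\pm1$. This completes the proof of Theorem \ref{thm_hemi}.\qed

\section{Implications and Examples}\label{sec_ex}

\subsection{Maps of degree two}
For $w\in S^{m-2}$ and $0\leq r\leq\frac\pi2$, consider
\[(\cos r\;w,\ \sin r\;e^{it})\mapsto(\cos\rho(r)\,w,\ \sin\rho(r)\,e^{2it}).\]
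Take $\rho$ smooth and zero near $0$, with $\rho(r)\leq r$, $0\leq\rho'\leq1+\delta$, and $\rho(r)=r$ for $r\geq\delta$. This map has degree two. One singular value is at most $2$, and the others are at most $1+\delta$ for small $\delta$. So part (2) of Theorem \ref{thm_hemi} is sharp, even as a statement about the $2$-dilation.

\subsection{Proof of Corollary \ref{cor_eta}}
The lower bound is Theorem \ref{thm_main}. For the upper bound, let $h:S^3\to S^2$ be the Hopf map, and regard $S^{m+1}\subset\BC^2\oplus\BR^{m-2}$. Choose a smooth concave function $\rho$ on $[0,\frac\pi2]$, equal to $\frac32r$ near $0$ and to $\frac\pi2$ near $\frac\pi2$. The map
\[f_0(\cos r\;y,\ \sin r\;w)=(\cos\rho(r)\,h(y),\ \sin\rho(r)\,w)\]
is homotopic to an iterated suspension of $h$, so it is non-trivial. It has the singular value $2\cos\rho/\cos r$ twice, and the others are at most $\frac32$. Hence $\lambda_1\lambda_2\leq4$, with equality only on $S^3=\{r=0\}$.

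We now bend this $3$-sphere. Put $Q(y)=(y_1^2,\sqrt2y_1y_2,y_2^2)\in\BC^3\subset\BR^{m-2}$ and
\[\iota_\delta(y)=(\cos\delta\;y,\ \sin\delta\;Q(y)).\]
On the horizontal planes of $h$, the induced metric is $1+\sin^2\delta$ times the round metric $g$, and these planes remain orthogonal to the fibers. The second fundamental form is $A=\delta(\nabla^2Q+Qg)+O(\delta^2)$. We have $\Delta Q=-8Q$, and the second derivative of $Q$ along a fiber is $-4Q$. So the horizontal trace of $A$ is $-2\delta Q+O(\delta^2)$.

Choose isometries $T_y$ from $\BR^{m-2}$ to the normal spaces of $\iota_\delta$, smooth in $(y,\delta)$ and equal to the identity at $\delta=0$. By isotopy extension, there is a smooth family of diffeomorphisms $\Theta_\delta$ with $\Theta_0=\mathrm{id}$ and
\[\Theta_\delta(\cos r\;y,\ \sin r\;w)=\cos r\;\iota_\delta(y)+\sin r\;T_yw\]
for small $r$. Let $f_\delta=f_0\circ\Theta_\delta^{-1}$.

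In the splitting given by the normal connection, the metric of the tube is block diagonal, with base block $(\cos r-\sin r\,A_w)^2$. The differential of $f_\delta$ is block diagonal up to an off-diagonal block of size $O(\delta r)$. Since $2>\frac32$, that block affects $\lambda_1\lambda_2$ only to second order. Therefore
\begin{align*}
\log\frac{\lambda_1\lambda_2}4&=2\log\frac{\cos\frac32r}{\cos r}-\log(1+\sin^2\delta)+r\operatorname{tr}_{\mathrm{hor}}A_w+O\big((r+\delta)^3\big)\\
&\leq-\tfrac54r^2-\delta^2+2\delta r+O\big((r+\delta)^3\big).
\end{align*}
The quadratic form is negative definite. So for small $\delta>0$ we have $\lambda_1\lambda_2<4$ on a tube of fixed radius. Outside the tube the same holds by continuity in $\delta$.\qed

\subsection{Complex projective spaces}
For $n>m\geq2$, the criterion of \cite{LTW} shows that a map $\BCP^n\to\BCP^m$ of $2$-dilation less than $\frac{2n-m+1}{m+1}$ is homotopically trivial. This bound also tends to $1$ when $n-m$ is fixed. Here the constant $2$ is much easier to reach, by Gromov's method of families of $2$-spheres.

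\begin{prop}
Let $n>m\geq1$, and use the Fubini--Study metrics of holomorphic sectional curvature $4$. A smooth map $f:\BCP^n\to\BCP^m$ of $2$-dilation less than $2$ is homotopically trivial.
\end{prop}

\begin{proof}
The cup product shows that $f$ has degree zero on lines. Give each line through a fixed point $o$ the metric induced by $f^*g_{\mathrm{FS}}+\delta g_{\mathrm{FS}}$. For small $\delta$, the restriction of $f$ to each line has energy less than $2\pi$. Run the harmonic map heat flow on each line. The holomorphic and antiholomorphic energies are equal, so both stay uniformly below $\pi$. For a harmonic sphere in $\BCP^m$, both are integer multiples of $\pi$ \cite{EW}. So no bubble and no non-constant limit can occur. By \cite{St}, the flows are smooth for all time and their energies tend to zero. The convergence is uniform by Dini's theorem, and small energy regularity makes all the images small at a late time.

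We obtain a homotopy, on the blow-up of $\BCP^n$ at $o$, to a map that is constant on each line. Lift the motion of the image of $o$ to $U(m+1)$, continuously in the line, and undo it. The corrected homotopy descends to $\BCP^n$ and ends at a constant map.
\end{proof}

\section{Comments on Other Approaches and Open Cases}\label{sec_com}

Our argument uses the roundness of both spheres, and gives no information on the mean curvature flow. For general manifolds, a small change in the computation of \cite{TTW} gives the following statement. It contains both main theorems of that paper, but does not change the constant for spheres. Positive parts of curvatures are used in a similar way in \cite{HT}.

\begin{prop}
The conclusion of Theorem \ref{thm_TTW} holds if its curvature assumption is replaced by $\Ric_1>0$ and
\[\Ric_1(u_1,u_1)\geq\frac12\sum_{k=2}^m\big(\kappa_1(u_1\wedge u_k)+\kappa_2(v_1\wedge v_k)\big)_+\]
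for all orthonormal $m$-frames $(u_k)$ of $\Sigma_1$ and $(v_k)$ of $\Sigma_2$.
\end{prop}

\begin{proof}
Use singular value frames, and put $S_k=\frac{1-\lambda_k^2}{1+\lambda_k^2}$. The curvature term in \cite[section 4]{TTW} is
\[\mathcal R=\sum_{i\neq j}\frac{2\lambda_i^2\rho_i}{(1+\lambda_i^2)^2(S_i+S_j)},\qquad\rho_i=\sum_{k\neq i}\frac{\kappa_1(i,k)-\lambda_k^2\kappa_2(i,k)}{1+\lambda_k^2}.\]
The proof in \cite[section 4.1]{TTW} needs only $\mathcal R\geq c\sum\lambda_i^2$ for area-decreasing maps, where $c>0$ may depend on an upper bound for $\lambda_1$.

Let $p_{ik}=(\kappa_1(i,k)+\kappa_2(i,k))_+$ for distinct $i,k\leq m$, and $p_{ik}=0$ otherwise. By assumption, $\delta_i=\Ric_1(u_i,u_i)-\frac12\sum_kp_{ik}\geq0$. Also $\rho_i\geq\delta_i+\frac12\sum_kS_kp_{ik}$. The regrouping in \cite[section 4.2]{TTW} applies to any symmetric non-negative weights. It bounds the contribution of the $p_{ik}$ to $\mathcal R$ from below by
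\[\sum_{i<j}\frac{(\lambda_i^2+\lambda_j^2)\,p_{ij}}{2(1+\lambda_i^2)(1+\lambda_j^2)}.\]
Adding the contribution of the $\delta_i$ gives $\mathcal R\geq c\sum\lambda_i^2\Ric_1(u_i,u_i)$.
\end{proof}

Sharp integral inequalities related to the complex Hopf fibrations were recently proved in \cite{WZ,Zh}. They concern integer invariants given by differential forms, whereas the classes in Theorem \ref{thm_hemi}(1) are torsion.

The assumption $m\geq8$ is needed for the bound $N-6\geq3$ in Lemma \ref{lem_c}. Together, Theorem \ref{thm_main} and Corollary \ref{cor_TTW} give $\vep(n,m)\geq2$ for all $n>m\geq2$ other than
\[(n,m)=(5,4),\ (6,5),\ (7,6),\ (8,6),\ (8,7),\ (9,7).\]
We do not treat these six pairs, nor part (2) of Theorem \ref{thm_hemi} for odd $m$.

\end{document}
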